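\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bC}{{\bf C}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bD}{{\bf D}}
\newcommand{\dH}{\dim_H}
\newcommand{\dT}{\dim_{top}}
\newcommand{\proof}{\noindent{\it Proof. }}
\newcommand{\eproof}{$\quad\Box$\par\medskip}

\begin{document}
\title{Fractal Julia sets in $\bC^2$ without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare Hausdorff and topological dimension for an arbitrary polynomial automorphism of $\bC^2$ that has nontrivial dynamics and does not increase volume. We prove that $\dH J^+>\dT J^+$ and that $\dH J>\dT J^++\dT J^--4$. For hyperbolic mappings the second inequality is Wolf's theorem $\dH J>\dT J$. If $J$ is connected, or if $K^+$ has an interior point, then $\dH J^+>3$ and the unstable slices of $J$ through saddle points have Hausdorff dimension greater than $1$. We also obtain $\dH J>\dT J$ whenever $J$ admits a dominated splitting.
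\end{abstract}

\section{Introduction}
Consider a polynomial automorphism $g$ of $\bC^2$ of dynamical degree $d\geq2$. Write $K^+$ and $K^-$ for the sets of points whose forward, respectively backward, orbit is bounded, and put $K=K^+\cap K^-$, $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The Jacobian determinant $a=\det Dg$ is a constant. Since $g$ may be exchanged with $g^{-1}$, we state our results for $|a|\leq1$.

In one variable the comparison of Hausdorff and topological dimension is complete. A polynomial Julia set which is not totally disconnected is a circle, an interval, or a set of Hausdorff dimension greater than $1$. This is due to Zdunik \cite{Z} in the connected case and to Przytycki and Zdunik \cite{PZ} in general.

In two variables such inequalities have depended on hyperbolicity. Wolf \cite[Theorems 3.4 and 4.11]{W} proved for hyperbolic $g$ that
\begin{equation}\label{wolf}
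\dT J^++\dT J^--4=\dT J<\dH J.
\end{equation}
For general $g$, Bedford and Kim \cite{BK} showed that $J^+$ is not a smooth hypersurface, and Cantat and Dujardin \cite{CD} showed that a slice of $J^+$ is never a rectifiable curve. The latter authors deduced that the unstable slices have Hausdorff dimension greater than $1$ if $g$ is hyperbolic and dissipative and $J$ is connected. They expect the one-dimensional alternative to hold for unstable slices in general.

Our main result compares the two ends of (\ref{wolf}) with no hypothesis on the dynamics, and it does the same for $J^+$.

\medskip\noindent
{\bf Theorem \ref{main}.} {\it For every $g$ with $|a|\leq1$,
$$\dT J^+<\dH J^+\qquad\mbox{and}\qquad \dT J^++\dT J^--4<\dH J.$$
Moreover $\dT J^-<\dH J^-$ if $J$ is disconnected, if $|a|=1$, if $|a|<d^{-1/2}$, or if $g$ is hyperbolic.}

\medskip
The proof also gives a two-dimensional version of Zdunik's theorem, in which there are no exceptional mappings.

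\medskip\noindent
{\bf Corollary \ref{zdunik}.} {\it If $|a|\leq1$ and either $J$ is connected or $K^+$ has an interior point, then $\dH J^+>3$ and $\dH (W^u(p)\cap J)>1$ for every saddle point $p$.}

\medskip
Here the interior of $K^+$ may be of any kind. It may consist of wandering domains, or of rotation domains which meet no unstable manifold. For hyperbolic $g$ we obtain the strict inequality separately for the stable and for the unstable slice (Corollary \ref{hyp}). We also prove $\dT J<\dH J$ under the sole assumption of a dominated splitting (Theorem \ref{dom}).

Some questions are left open. We do not prove $\dT J<\dH J$ for every $g$, because we do not know whether the equality in (\ref{wolf}) survives without hyperbolicity. We do not decide whether $\dT J^-<\dH J^-$ when $g$ is not hyperbolic, $J$ is connected and $d^{-1/2}\leq|a|<1$. Nor do we show that one continuum in one unstable slice always forces dimension greater than $1$.

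The proof produces, on every curve close to a given piece of unstable manifold, disjoint discs of arbitrarily large total radius which return to that piece. Divergence of such a sum is a familiar route to dimension greater than $1$ in one variable; compare \cite{BKZ} and \cite{PZ}. We find the discs by an argument of Wiman--Valiron type \cite{H}, and we normalize them by the Green function as in \cite{BS8}. In the connected case we combine the rigidity theorem of \cite{CD} with Jones's theorem \cite{Jo}, in the spirit of \cite{BJ}. In the disconnected case there is a difficulty which has no counterpart in one variable: the part of $J^+$ that has topological dimension $3$ need not meet any unstable manifold. We overcome it by a residue inequality, which carries a lower bound from that part to any unstable curve with escaping boundary.

Section 2 fixes the notation and lists the results that we quote. Section 3 contains a criterion for large dimension. We verify it for connected Julia sets in Section 4 and for disconnected ones in Section 5. The main theorem and its consequences are derived in Section 6.

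\section{Notation and Preliminaries}
By \cite{FM} we may take $g$ in the set $\mathcal H_d$ of compositions of mappings $(z,w)\mapsto(P(z)+bw,z)$, where $\deg P\geq2$, $b\neq0$, and the product of the degrees is $d$. Exchanging the coordinates turns $g^{-1}$ into an element of $\mathcal H_d$. So that our statements apply to $g^{-1}$ as well, {\it we impose no restriction on $a$ before Section 6.}

We write $g^n=(z_n,w_n)$ and $\bD_r=\{\zeta\in\bC:|\zeta|<r\}$. If $D$ is a disc, $2D$ is the concentric disc of twice the radius. Affine maps of $\bC$ are nonconstant and complex affine. The letters $C$ and $c$ denote positive constants which may change from line to line.

The following facts can be found in \cite{BS1} and \cite{FS}. The Green functions $G^\pm=\lim d^{-n}\log^+|g^{\pm n}|$ are plurisubharmonic and locally H\"older continuous. They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ g=d^{\pm1}G^\pm$. Moreover
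\begin{equation}\label{G}
G(x):=\max(G^+(x),G^-(x))=\log(1+|x|)+O(1).
\end{equation}
For large $R$ put $B_R=\{|z|,|w|<R\}$, $V_R^+=\{|z|\geq\max(|w|,R)\}$ and $V_R^-=\{|w|\geq\max(|z|,R)\}$. Then $g^{\pm1}$ maps each of $V_R^\pm$ and $B_R\cup V_R^\pm$ into itself. It increases the larger coordinate on $V_R^\pm$, and $\inf_{V_R^\pm}G^\pm>0$. From the form of $g$ one has
\begin{equation}\label{asym}
\begin{array}{ll}
z_1={\rm const}\cdot z^d\,(1+O(|z|^{-1}))&\mbox{on }V_R^+,\\[1mm]
G^-=\log|w|+\gamma_0+O(|w|^{-1})&\mbox{on }V_R^-,\\[1mm]
|w|\leq C(1+|z|)^{1/2}&\mbox{on }K^-,
\end{array}
\end{equation}
where $\gamma_0$ is a constant.

For a saddle periodic point $p$, let $\psi_p:\bC\to W^u(p)$ be the linearizing parametrization, and let $Z_p=\psi_p^{-1}(K^+)$. If $p$ is fixed, then $g\psi_p(\zeta)=\psi_p(\lambda\zeta)$, where $\lambda$ is the unstable multiplier. We call $g$ {\it unstably disconnected} if some Jordan curve in $\bC\setminus Z_p$ encloses a point of $Z_p$, and {\it unstably connected} otherwise. We use four known results.

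\begin{enumerate}
\item[(F1)] \cite{BS6} Unstable connectedness does not depend on $p$. If $|a|\leq1$, it is equivalent to the connectedness of $J$, and to that of $K$. If $|a|>1$, then $g$ is unstably disconnected.

\item[(F2)] Let $\varphi$ be a holomorphic map of a disc into $\bC^2$ such that $G^+\circ\varphi$ is not harmonic, and let $p$ be a saddle fixed point. Then $\varphi$ meets $W^s(p)$ transversally at some parameter $\zeta_0$ (\cite{BLS}, \cite[Lemma 5.1]{DL}). For some $\beta\neq0$ one then has $g^l\varphi(\zeta_0+\beta\lambda^{-l}\zeta)\to\psi_p(\zeta)$ locally uniformly in $\bC$ (\cite[Lemma 4.2]{DF}; see also \cite[Section 2]{CD}).

\item[(F3)] \cite[Section 2 and Theorem C]{CD} If $\partial Z_p$ is contained in a real line, then it is totally disconnected.

\item[(F4)] \cite{A} A closed subset of $\bR^4$ of topological dimension $3$ disconnects some open ball. By the Phragm\'en--Brouwer property \cite{Wi}, one of the components of its intersection with that ball already does so.
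\end{enumerate}

Let $\nu$ be an ergodic invariant probability measure with entropy $h_\nu>0$. By Ruelle's inequality its Lyapunov exponents are $\lambda^u_\nu>0$ and $-\lambda^s_\nu<0$, and
\begin{equation}\label{lyap}
\lambda^s_\nu=\lambda^u_\nu-\log|a|,\qquad h_\nu\leq\min(2\lambda^u_\nu,\log d).
\end{equation}
We define
$$\delta^{u/s}=\sup_\nu\ h_\nu/\lambda_\nu^{u/s}.$$
These numbers are positive, because $g$ has entropy $\log d$. They are unchanged when $g$ is replaced by an iterate, and they are exchanged when $g$ is replaced by $g^{-1}$. Thus we may assume that any finitely many given saddle points are fixed. The next lemma is a standard consequence of Pesin theory.

\begin{lemma}\label{pesin}
We have $\dH J^\pm\geq2+\delta^{u/s}$, and $\dH J\geq h_\nu/\lambda^u_\nu+h_\nu/\lambda^s_\nu$ for each $\nu$ as above.
\end{lemma}
\proof The derivatives of $g^{\pm n}$ stay bounded at interior points of $K^\pm$. Hence $\nu(J)=1$, and the stable manifold of $\nu$-almost every point lies in $J^+$. By \cite{LY} and \cite{BPS}, the unstable conditional measures have dimension $h_\nu/\lambda^u_\nu$, and $\nu$ has dimension $h_\nu/\lambda^u_\nu+h_\nu/\lambda^s_\nu$. This gives the second claim.

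Using a Pesin block, we find local coordinates $(\xi,\eta)$ and a compact set $S\subset\{\eta=0\}$ with $\dH S\geq h_\nu/\lambda^u_\nu$, such that the local stable manifolds through $S$ are disjoint graphs over a disc in the $\eta$-plane. They form a holomorphic motion of $S$. It is therefore bi-H\"older, with an exponent that tends to $1$ as $\eta\to0$. So for each $\epsilon>0$, all slices of $J^+$ with small $\eta$ have dimension at least $\dH S-\epsilon$. The slicing inequality \cite[Theorem 7.7]{M} gives $\dH J^+\geq2+\dH S$. The set $J^-$ is treated in the same way. \eproof

\section{Doubling discs and a criterion for large dimension}
In this section we reduce lower bounds for $\delta^u$ to a packing problem in the plane. For a function $u\geq0$ and a set $X$ we write $u(X)=\sup_Xu$. A closed disc $D$, of radius $s(D)$, is {\it doubling} for $u$ if $u$ vanishes at its centre and
$$0<u(2D)\leq e^{36}u(D).$$
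The first lemma shows that doubling discs are plentiful.

\begin{lemma}\label{wv}
There are absolute constants $C_0$ and $c$ with the following property. Let $u$ be continuous and subharmonic on $\{|y-y_0|<C_0\rho\}$, with $0\leq u\leq e^{-2}$. Suppose that $u$ is harmonic where it is positive, and that $y_0\in\partial\{u=0\}$. Then there is a finite family of doubling discs $D$, whose doubles are pairwise disjoint, such that:

{\rm i)} $\sum s(D)\geq c\rho$;

{\rm ii)} $s(D)\geq c\rho/(\log u(D))^2$;

{\rm iii)} for each $D$ there is a closed disc with centre $y_0$ and radius in $[\rho,C_0\rho)$ which contains $2D$ and on which $u\leq e^{36}u(D)$.
\end{lemma}
\proof Take $C_0=2^{40}e^{100}$. The function $U(r)=\max_{|y-y_0|\leq r}u(y)$ is continuous, strictly increasing, and convex in $\log r$. If $U(2r)\leq eU(r)$ for some $r\in[\rho,C_0\rho/2)$, then the single disc $\{|y-y_0|\leq r\}$ will do. Assume that there is no such $r$.

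Define $r_j$ by $U(r_j)=e^jU(\rho)$, and put $\sigma_j=\log(r_j/r_{j-1})$. Let $N$ be the first index with $r_N\geq e^{100}\rho$. By our assumption $r_j$ exists and $\sigma_j<\log2$ for $j\leq N+36$. Convexity gives $\sigma_{j+1}\leq e\sigma_j$. Call $j\in\{1,\dots,N\}$ {\it good} if
$$\Sigma_j:=\sigma_{j+1}+\dots+\sigma_{j+36}\geq9\sigma_j.$$
Since $100\leq\sigma_1+\dots+\sigma_N\leq101$, we have $\sum_{j\leq N}\Sigma_j\geq36\cdot64$. The indices which are not good contribute at most $909$ to this sum. Also $\Sigma_j\leq2e^{36}\sigma_j$. Hence the sum of $\sigma_j$ over the good indices exceeds $2e^{-36}$.

We discard the good indices with $\sigma_j<e^{-36}(\log U(r_j))^{-2}$. The numbers $\log U(r_j)$ are at most $-2$ and differ by integers, so this removes less than $e^{-36}$ from the sum.

Let $j$ be a remaining index. Put $s_j=r_j-r_{j-1}$, so that $\rho\sigma_j/2\leq s_j\leq r_j\sigma_j$. Choose $y'_j$ with $|y'_j-y_0|=r_j$ and $u(y'_j)=U(r_j)$. At some point at distance $s_j$ from $y'_j$ we have $u\leq u(y'_j)/e$. By Harnack's inequality $u$ therefore has a zero within distance $3s_j$ of $y'_j$. Let $D_j$ be the closed disc of radius $3s_j$ about this zero. Then $u(D_j)\geq U(r_j)$, and on $2D_j$ we have
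$$|y-y_0|\leq r_j+9s_j\leq r_je^{9\sigma_j}\leq r_{j+36}.$$
So $D_j$ is doubling and satisfies iii). It satisfies ii) because $|\log U(r_j)|\leq|\log u(D_j)|+36$.

Finally, select discs with disjoint doubles greedily, in order of decreasing radius. If $2D_i$ meets $2D_j$ and $s_i\leq s_j$, then the interval $(r_{i-1},r_i)$ lies within $19s_j$ of $r_j$. These intervals are disjoint, so the selected discs carry a fixed proportion of $\sum s_j$. This gives i). \eproof

By a {\it curve} we mean a holomorphic map $\psi:\bD_2\to K^-$. Curves carry the topology of locally uniform convergence. We put $u_\psi=G^+\circ\psi$ and $Z_\psi=\{u_\psi=0\}$. The boundary $\partial Z_\psi$ in $\bD_2$ is the support of the Laplacian of $u_\psi$. Hence, if $\psi_n\to\psi$, then each point of $\partial Z_\psi$ is a limit of points of $\partial Z_{\psi_n}$.

Let $D\subset\bD_2$ be a doubling disc for $u_\psi$, with centre $y$, with $2D\subset\bD_2$ and with $u_\psi(D)<1$. Its {\it level} $n(D)$ is the integer for which $1\leq d^{n(D)}u_\psi(D)<d$. The curve
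$$\varphi_D(\zeta)=g^{n(D)}\psi(y+s(D)\zeta)$$
belongs to the set
$$\mathcal D=\{\varphi:\ u_\varphi(0)=0,\ u_\varphi(\overline\bD_1)\geq1,\ u_\varphi(\bD_2)\leq e^{36}d\},$$
which is compact by (\ref{G}). The next lemma says that each doubling disc contains copies, of definite size, of any given pieces of unstable manifolds.

\begin{lemma}\label{copy}
Let $\chi_1,\dots,\chi_N$ be maps of the form $\psi_q\circ A$, where $q$ is a saddle fixed point and $A$ is affine, and let $\epsilon>0$. There are $c>0$ and $l_0$ with the following property. For all $\psi$ and $D$ as above there exist $l\in\{1,\dots,l_0\}$ and affine maps $A_1,\dots,A_N$ with
$$|A_i'|\geq c\,s(D),\qquad A_i(\overline\bD_2)\subset\tfrac32D,\qquad|g^{n(D)+l}\psi A_i-\chi_i|<\epsilon\ \mbox{ on }\overline\bD_2.$$
\end{lemma}
\proof If $\varphi\in\mathcal D$, then $u_\varphi$ is not harmonic on $\bD_{3/2}$. By (F2), for every large $l$ there are affine maps $A_i:\overline\bD_2\to\bD_{3/2}$ with $|g^l\varphi A_i-\chi_i|<\epsilon$ on $\overline\bD_2$. A choice of $l$ and $A_i$ for $\varphi$ also works for all nearby curves. By compactness finitely many choices suffice for $\mathcal D$. Now take $\varphi=\varphi_D$. \eproof

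For a curve $\psi$ and $0<t\leq1$ we define
$$P_t(\psi)=\sup\sum s(D)^t,$$
where the supremum is taken over finite families of disjoint closed discs $D\subset\bD_1$ with centres in $\partial Z_\psi$. For a saddle fixed point $p$, let $\mathcal W_p$ be the closure of the set of curves $\psi_p\circ A$ with $A$ affine.

\begin{proposition}\label{crit}
Let $\psi_0=\psi_p\circ A_0$ with $A_0$ affine. Suppose that $P_t(\psi)=\infty$ for all $\psi\in\mathcal W_p$ close to $\psi_0$. Then $\delta^u>t$ and $\dH(W^u(p)\cap J)>t$.
\end{proposition}
\proof Let $\mathcal N=\{\psi\in\mathcal W_p:|\psi-\psi_0|\leq\epsilon\mbox{ on }\bD_2\}$. This set is compact. For small $\epsilon$ its members satisfy $P_t=\infty$ and are uniformly bi-Lipschitz on $\overline\bD_1$.

Let $\psi\in\mathcal N$. There are packings by arbitrarily small discs for which $\sum s(D)^t$ is as large as we like. In each of these discs we apply Lemma \ref{wv}. Since $t\leq1$, the sum of the $t$-th powers of the radii drops by at most a constant factor. Lemma \ref{copy}, with $\chi_1=\psi_0$, now gives finitely many affine maps $A_i$ and integers $n_i\geq1$ such that the discs $A_i(\overline\bD_2)\subset\bD_1$ are disjoint and
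\begin{equation}\label{system}
\sum|A_i'|^t\geq2,\qquad|g^{n_i}\psi A_i-\psi_0|<\epsilon\ \mbox{ on }\overline\bD_2.
\end{equation}
The same system $(A_i,n_i)$ works for all nearby curves. So finitely many systems suffice for $\mathcal N$, and we assign one of them to each $\psi\in\mathcal N$. Let $T$ be the largest $n_i$ that occurs.

The curves $g^{n_i}\psi A_i$ belong to $\mathcal N$ again, so we can iterate, starting from $\psi_0$. In generation $N$ we obtain a finite family of curves $\psi_v=g^{n_v}\psi_0A_v\in\mathcal N$ with
$$N\leq n_v\leq TN,\qquad|A_v'|\leq2^{-N},\qquad\sum_v|A_v'|^t\geq2^N.$$
Let $\Xi=\bigcap_N\bigcup_vA_v(\overline\bD_1)$. Every disc $A_v(\bD_1)$ meets $\partial Z_{\psi_0}$, so $\psi_0(\Xi)\subset W^u(p)\cap J$. For some $t'>t$ all our systems satisfy $\sum|A_i'|^{t'}\geq1$. The mass distribution principle then gives $\dH\Xi\geq t'$.

To bound $\delta^u$, let $\hat g$ be the map induced by $g$ on complex tangent lines, and let $\phi(x,e)=\log\|Dg(x)|_e\|$. Let $\Lambda$ be the closure of the union of the forward orbits of the tangent lines to $\psi_0$ at the points of $\Xi$. This set is compact. At a point of $\Xi\cap A_v(\overline\bD_1)$, the Birkhoff sum of $\phi$ of length $n_v$ equals $-\log|A_v'|+O(1)$. Hence $\int\phi\geq(\log2)/T$ for every invariant probability measure on $\Lambda$.

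For each $N$ there is an $n\in[N,TN]$ such that the members $v$ of generation $N$ with $n_v=n$ satisfy $\sum|A_v'|^t\geq2^N/(TN)$. Choose one point of $\Xi$ in each of the corresponding discs. The orbits of two such points are a fixed distance apart at the time of their last common ancestor. So the topological pressure of $-t\phi$ on $\Lambda$ is positive. The variational principle provides an ergodic measure $\hat\nu$ with
$$h_{\hat\nu}>t\int\phi\,d\hat\nu>0.$$

Let $\nu$ be the projection of $\hat\nu$ to $\bC^2$. The number $\int\phi\,d\hat\nu$ is one of its Lyapunov exponents. If the two exponents were equal, $\nu$ would be carried by a repelling cycle. Then $\hat g$ would act on the fibres by M\"obius maps, and $h_{\hat\nu}$ would vanish. So the exponents differ, and $\hat\nu$ is carried by an Oseledets line field. Therefore $h_\nu=h_{\hat\nu}>0$ and $\int\phi\,d\hat\nu=\lambda^u_\nu$, which gives $\delta^u>t$. \eproof

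\section{Connected Julia sets}
We now verify the criterion for unstably connected mappings. We need the following theorem of Jones \cite{Jo}. Let $X\subset\bC$ be a continuum of finite length. For a dyadic square $S$ of side $|S|$, let $\beta(S)|S|$ be the width of the thinnest strip containing $X\cap3S$. Then $\sum_S\beta(S)^2|S|<\infty$.

\begin{theorem}\label{conn}
Let $g\in\mathcal H_d$ be unstably connected. Then $\delta^u>1$, and $\dH(W^u(p)\cap J)>1$ for every saddle point $p$.
\end{theorem}
\proof We may assume that $p$ is fixed. Let $\psi_0$ be the restriction of $\psi_p$ to $\bD_2$, so that $0\in\partial Z_{\psi_0}$. Let $\psi\in\mathcal W_p$ be so close to $\psi_0$ that $\partial Z_\psi$ meets $\bD_1$. By Proposition \ref{crit} it is enough to prove that $P_1(\psi)=\infty$.

We claim that $\partial Z_\psi\cap\bD_1$ contains a nondegenerate continuum $X$. If not, then its complement in $\bD_1$ is connected, and so $u_\psi>0$ there. Some Jordan curve in this complement encloses a point of $\partial Z_\psi$. The same is then true for the curves $\psi_p\circ A$ close to $\psi$, which contradicts unstable connectedness.

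In particular $\partial Z_p$ is not totally disconnected. By (F3) it contains three points which are not collinear. We apply Lemma \ref{copy} to a map $\psi_p\circ A$ which has these points in $\bD_1$. It follows that for every small doubling disc $D$ of $u_\psi$, the disc $2D$ contains three closed discs of radius $c\,s(D)$, centred on $\partial Z_\psi$, such that no line meets all three of their doubles. Call $D$ {\it bent} if $X$ meets all three discs.

Suppose that $P_1(\psi)<\infty$. Then $X$ is covered by $O(1/s)$ discs of radius $s$, so it has finite length. For small $s$ choose at least $c/s$ disjoint discs of radius $s$ centred on $X$, and apply Lemma \ref{wv} in each. We get doubling discs within distance $s$ of $X$, with disjoint doubles and with total radius at least some $c_1>0$ independent of $s$.

A bent disc $D$ lies in $3S$ for a dyadic square $S$ of comparable size with $\beta(S)\geq c$. Each $S$ arises from boundedly many of our discs. By Jones's theorem the total radius of the bent discs tends to $0$ with $s$. The double of each remaining disc $D$ contains a closed disc of radius $c\,s(D)$ which is centred on $\partial Z_\psi$ and misses $X$.

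Thus every neighbourhood of $X$ contains a finite disjoint family of closed discs, centred on $\partial Z_\psi$ and missing $X$, of total radius at least some fixed $c_2>0$. Such a family has positive distance from $X$. So we can add a second family closer to $X$, then a third, and so on. This contradicts $P_1(\psi)<\infty$. \eproof

\section{Residues and disconnected Julia sets}
The aim of this section is to show that $\dT J^+=3$ forces large packings on all curves with escaping boundary. We fix a curve $\psi$ which is an embedding on $\bD_1$, and we write $u=u_\psi$ and $Z=Z_\psi$. We assume that there is a Jordan domain $\Delta$, with smooth boundary and with $\overline\Delta\subset\bD_1$, such that
\begin{equation}\label{closed}
u>0\ \mbox{ on }\partial\Delta,\qquad Z\cap\Delta\neq\emptyset.
\end{equation}
Put $\Gamma=\psi(\Delta)$ and $f_m=z_m\circ\psi$. Constants may depend on $\psi$.

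For large $k$ we have $g^k\psi(\partial\Delta)\subset V_R^+$, and $|f_k|>R_k:=\exp(c_0d^k)$ on $\partial\Delta$ for some $c_0>0$. By (\ref{asym}) the winding number of $f_k$ along $\partial\Delta$ is $\kappa d^k$, where $\kappa$ does not depend on $k$. It is positive because $Z$ meets $\Delta$. Replacing $\psi$ by $g^l\psi$ changes neither $Z$ nor $P_t(\psi)$, and it multiplies $\kappa$ by $d^l$. So we may assume that $\kappa\geq2$.

We first construct equations for $\Gamma$ which are of moderate size along bounded orbits and very large along orbits that escape in backward time.

\begin{lemma}\label{H}
For large $k$ there are holomorphic functions $H_k$ on $\{|z_k|<R_k\}$ with the following properties.

{\rm i)} $H_k$ vanishes exactly on $\Gamma$, and $dH_k\neq0$ there.

{\rm ii)} For each bounded set $B$ and each large $k_1$, we have $1/2\leq|H_k/H_{k_1}|\leq2$ at every $x$ such that $g^j(x)\in B$ for $k_1\leq j\leq k$.

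{\rm iii)} If $r$ is large, and $k$ is large in terms of $r$, then $|H_k(x)|\geq e^{d^k}(1+|x|)$ whenever $|z_k(x)|\leq|w_k(x)|$ and $r\leq|w_k(x)|\leq2r$.
\end{lemma}
\proof For $|z|<R_k$ let
$$F_k(z,w)=\prod_{\zeta\in\Delta,\ f_k(\zeta)=z}\big(w-w_k\psi(\zeta)\big),$$
where the $\kappa d^k$ solutions $\zeta$ are counted with multiplicity. This is a reduced equation of the smooth curve $g^k(\Gamma)$. So $H_k=e^{\gamma_0\kappa d^k}F_k\circ g^k$ satisfies i). Moreover
$$\log|H_k|=\kappa G^-+\Theta_k\circ g^k,\qquad\mbox{where }\ \Theta_k=\log|F_k|-\kappa d^k(G^--\gamma_0).$$
The last two estimates in (\ref{asym}) give, for large $R$,
\begin{equation}\label{theta}
|\Theta_k|\leq Cd^k|w|^{-1/2}\qquad\mbox{on }V_R^-\cap\{|z|<R_k\}.
\end{equation}

If $x$ is as in iii), then $G^-(x)\geq d^k(\log r-C)$, and $\log(1+|x|)\leq G^-(x)+C$ by (\ref{G}). Since $\kappa\geq2$, property iii) follows from (\ref{theta}).

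To prove ii), let $g^{j+1}(x)=(q,\tau_0)\in B$, and put $t_j=R_j^{1/(2d)}$. Consider the disc $\tau\mapsto g^{-j-1}(q,\tau)$, $|\tau|\leq t_j$. On it we have $|z_j|\leq Ct_j^d<R_j$ if $j$ is large. So $H_{j+1}/H_j$ is holomorphic and has no zeros there. For $|\tau|=t_j$, both $(q,\tau)$ and $g^{-1}(q,\tau)$ lie in $V^-_{t_j}$. Hence (\ref{theta}) gives
$$\big|\log|H_{j+1}/H_j|\big|\leq Cd^jt_j^{-1/2}$$
on the boundary of the disc. By the maximum principle this also holds at $x$. The right-hand side is summable in $j$. \eproof

Fix a large $R$ with $\Gamma\subset B_R$, and fix $r\geq4R$ as in Lemma \ref{H} iii). Let $Q=\{q\in\bC:R\leq|q|\leq2R\}$ and $B=\overline B_{2r}$. The properties of $g^{-1}$ on $B_{3R}\cup V^-_{3R}$ show that, for $0\leq k\leq m$,
\begin{equation}\label{trap}
|z_m(x)|\leq2R\ \mbox{ and }\ |w_k(x)|\leq2r\quad\Longrightarrow\quad g^j(x)\in B\ \mbox{ for }k\leq j\leq m.
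\end{equation}
We write $dA$ for area, $dV$ for volume and $\nabla$ for the complex gradient, and we put
$$I_m=\int_{B\cap\{z_m\in Q\}}|\nabla z_m|\,dV.$$
The following inequality is the main tool of this section.

\begin{lemma}\label{res}
There are $k_1$ and $C$ with the following property. Let $k_1\leq k\leq m$, and let $E\subset B\cap\{z_m\in Q\}$ be measurable. Let $Y\subset\Delta$ be a measurable set which contains every $\zeta$ such that $\psi(\zeta)$ is joined to a point of $E$ by a connected set on which $z_m$ is constant and $|w_k|\leq2r$. Then
$$\int_E|\nabla z_m|\,dV\leq Cm\left(\int_Y|f_m'|\,dA+e^{-d^k}|a|^{-k}I_{m-k}\right).$$
\end{lemma}
\proof For $q\in Q$ put $\gamma(\tau)=g^{-m}(q,\tau)$, $h=H_k\circ\gamma$ and $E_q=\gamma^{-1}(E)$. Since $\det Dg^m=a^m$, we have
\begin{equation}\label{gamma}
\gamma'=a^{-m}(-\partial_wz_m,\ \partial_zz_m),\qquad dA(q)\,dA(\tau)=|a|^{2m}dV.
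\end{equation}

Take $k_1$ large. Then for $x\in E$ and $k\leq j\leq m$, the number $G^-(g^jx)$ is so small that $g^j(x)\in B_R\cup V_R^+$. Hence $|w_j(x)|\leq2R$. In particular $|\tau|\leq2R$ and $|w_k\gamma(\tau)|\leq2R$ on $E_q$. By (\ref{trap}) and Lemma \ref{H} ii), we also have $|h|\leq C$ on $E_q$.

For $s\in[r,2r]$ let $\Omega_s$ be the union of those components of $\{|w_k\gamma|<s\}$ which meet $E_q$. It is bounded, because $w_k\gamma$ is a nonconstant polynomial. By (\ref{trap}), $h$ is holomorphic near $\overline\Omega_s$. Each zero $\tau_j$ of $h$ in $\Omega_s$ satisfies $\gamma(\tau_j)=\psi(\zeta_j)$, with $\zeta_j\in Y$ and $f_m(\zeta_j)=q$. At this point the vector $(\partial_wH_k,-\partial_zH_k)$ is tangent to $\Gamma$. Its length is at least $c$, by (\ref{trap}) and Lemma \ref{H} i), ii). So (\ref{gamma}) gives
\begin{equation}\label{hprime}
|h'(\tau_j)|\geq c\,|a|^{-m}|f_m'(\zeta_j)|.
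\end{equation}
We disregard the finitely many critical values $q$ of $f_m|_\Delta$, so that all these zeros are simple.

Let $\tau_0\in E_q$ with $h(\tau_0)\neq0$. We apply the residue theorem on $\Omega_s$ to
$$\tau\longmapsto\frac{\gamma(\tau)-\gamma(\tau_0)}{h(\tau)(\tau-\tau_0)^2},$$
whose residue at $\tau_0$ is $\gamma'(\tau_0)/h(\tau_0)$. By (\ref{trap}), Lemma \ref{H} iii) applies on $\partial\Omega_s$. We obtain
\begin{equation}\label{cauchy}
|\gamma'(\tau_0)|\leq C\sum_j\frac{|\gamma(\tau_j)-\gamma(\tau_0)|}{|h'(\tau_j)|\,|\tau_j-\tau_0|^2}+Ce^{-d^k}\int_{\partial\Omega_s}\frac{|d\tau|}{|\tau-\tau_0|^2}.
\end{equation}

The map $g^{-1}$ is Lipschitz on $B$. Therefore (\ref{trap}) implies
$$|\gamma(\tau_j)-\gamma(\tau_0)|\leq\min(C,C^m|\tau_j-\tau_0|).$$
In the same way $|\tau-\tau_0|\geq C^{-m}$ for $\tau\in\partial\Omega_s$, because $|w_k\gamma(\tau)|-|w_k\gamma(\tau_0)|\geq2R$. So each kernel in (\ref{cauchy}) has integral at most $Cm$ over $\tau_0\in E_q$. We integrate over $E_q$, use (\ref{hprime}), and average over $s$ by the coarea formula. This gives
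$$\int_{E_q}|\gamma'|\,dA\leq Cm\Bigg(|a|^m\sum_{\zeta\in Y,\ f_m(\zeta)=q}\frac1{|f_m'(\zeta)|}+e^{-d^k}\int_{\{|w_k\gamma|\leq2r\}}|(w_k\gamma)'|\,dA\Bigg).$$

Now we integrate over $q\in Q$. By (\ref{gamma}) the left side becomes $|a|^m\int_E|\nabla z_m|\,dV$. The sum becomes at most $\int_Y|f_m'|\,dA$. By (\ref{trap}), and by (\ref{gamma}) with $m-k$ in place of $m$, the last integral becomes at most $|a|^{m-k}I_{m-k}$. It remains to divide by $|a|^m$. \eproof

Lemma \ref{res} loses a factor $m$, and a further factor $\log m$ will be lost in passing from integrals to packings. The next proposition rests on the divergence of $\sum1/(m\log m)$.

\begin{proposition}\label{pack}
Suppose that $\dT J^+=3$, and let $\psi$ be as above. Then $P_t(\psi)=\infty$ for all $t<1$. If in addition $g$ is unstably disconnected and $K$ is disconnected, then $P_1(\psi)=\infty$.
\end{proposition}
\proof {\it Step 1. A lower bound near $J^+$.} By (F4) there are an open ball $B^*$ and a connected, relatively closed set $X\subset B^*\cap J^+$ which disconnects $B^*$. We may assume that $R$ was chosen with $B^*\subset B_R$. Then $|z_m|<R$ on $X$ for all $m\geq0$. Let $X_m$ be the component of $B^*\cap\{|z_m|\leq2R\}$ that contains $X$, and let $E_m=X_m\cap\{z_m\in Q\}$.

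Choose $x_1\in B^*\setminus K^+$, and choose $x_2$ in another component of $B^*\setminus X$. Every small translate of the segment $[x_1,x_2]$ meets $X$. For large $m$ we have $|z_m|>2R$ near $x_1$. So each translate contains a subsegment in $E_m$ along which $|z_m|$ passes from $R$ to $2R$. Fubini's theorem gives
\begin{equation}\label{source}
\int_{E_m}|\nabla z_m|\,dV\geq c\qquad\mbox{for large }m.
\end{equation}

\medskip
{\it Step 2. The case $t<1$.} Let $\rho(\zeta)={\rm dist}(\zeta,Z)$. If $\zeta\in\Delta$ and $f_m(\zeta)\in Q$, then $g^m\psi(\zeta)\in V_R^+$. For large $m$ it follows that
\begin{equation}\label{level}
c\leq d^mu(\zeta)\leq C,\qquad\rho(\zeta)\geq C^{-m},\qquad|f_m'(\zeta)|\leq C/\rho(\zeta).
\end{equation}
The second estimate comes from the H\"older continuity of $u$. For the third, note that $f_m$ is bounded within distance $\rho(\zeta)/2$ of $\zeta$, by Harnack's inequality and (\ref{G}). The first estimate shows that the sets $\Delta\cap\{f_m\in Q\}$ have bounded overlap.

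Lemma \ref{res} with $k=m$, together with (\ref{source}) and (\ref{level}), gives
$$\int_{\Delta\cap\{f_m\in Q\}}\frac{dA}\rho\geq\frac cm$$
for large $m$. Hence $\int_{\Delta\setminus Z}dA/\rho=\infty$. On the other hand, if $P_t(\psi)<\infty$, then $\partial Z\cap\Delta$ is covered by $O(s^{-t})$ discs of radius $s$, so that
\begin{equation}\label{area}
{\rm area}\{\zeta\in\Delta:0<\rho(\zeta)<s\}\leq Cs^{2-t}.
\end{equation}
For $t<1$ this would make the integral finite. The first claim follows.

From now on we make the additional assumptions, and we suppose that $P_1(\psi)<\infty$. Then (\ref{area}) gives
\begin{equation}\label{log}
\int_{\Delta\cap\{\rho\geq s\}}\frac{dA}\rho\leq C\log\frac1s\qquad(0<s\leq1/2).
\end{equation}
By (\ref{level}) we get $\int_{\Delta\cap\{f_m\in Q\}}|f_m'|\,dA\leq Cm$. Applying Lemma \ref{res} with $k=m$ and $E=B\cap\{z_m\in Q\}$, we conclude that
\begin{equation}\label{apriori}
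I_m\leq C(1+m)^2\qquad\mbox{for all }m\geq0.
\end{equation}

\medskip
{\it Step 3. Points which follow the itinerary of $X$.} Choose $\eta>0$ and disjoint open sets $N_1,N_2$, both meeting $K$, whose union contains $\{G\leq\eta\}$. Each $N_i$ contains a saddle point $p_i$. Indeed, saddle points are dense in the support of $(dd^cG)^2$ \cite{BS3}. If this measure vanished on $N_i\cap\{G<\eta\}$, the comparison principle would give $G\equiv\eta$ there, which is absurd. We may assume that $p_1$ and $p_2$ are fixed, by passing to an iterate of $g$ at the outset.

Choose $k_2$ with $d^{-k_2}\max_BG\leq\eta$. For $j\geq k_2$ the connected set $g^j(X)$ lies in one of the two sets, say in $N_{i(j)}$. By (\ref{trap}) and connectedness, $g^j(X_m)\subset N_{i(j)}$ for $k_2\leq j\leq m-k_2$.

Let $L>1$ be a parameter, let $M$ be an integer which is large in terms of $L$, and put $k=\lfloor\sqrt{\log M}\rfloor$. {\it No constant below depends on $L$ or $M$.} For $M\leq m\leq M^L$ define
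$$Y_m=\{\zeta\in\Delta:\ f_m(\zeta)\in Q,\ \ g^j\psi(\zeta)\in N_{i(j)}\mbox{ for }k+k_2\leq j\leq m-k_2\}.$$
Consider a connected set which meets $E_m$, and on which $z_m$ is constant and $|w_k|\leq2r$. By (\ref{trap}) its image under $g^j$ lies in $\{G\leq\eta\}$ for $k+k_2\leq j\leq m-k_2$. So this image lies in $N_{i(j)}$. Therefore Lemma \ref{res} applies with $E=E_m$ and $Y=Y_m$.

By (\ref{apriori}) the error term $e^{-d^k}|a|^{-k}I_{m-k}$ is smaller than any fixed negative power of $M$, once $M$ is large. Thus (\ref{source}) and (\ref{level}) give $\int_{Y_m}dA/\rho\geq c/m$. Put $Y=\bigcup Y_m$ and $\ell=\log\log(1/u)$. On $Y_m$ we have $\ell=\log m+O(1)$, and so
$$\int_Y\frac{dA}{\rho\,\ell}\geq c\sum_{M\leq m\leq M^L}\frac1{m\log m}\geq c\log L.$$

By H\"older continuity there is a constant $C_1$ such that each doubling disc of radius at most $C_0C_1^{-k}$ near $\overline\Delta$ has level at least $k+k_2$. By (\ref{log}), the points with $\rho\geq C_1^{-k}$ contribute at most $Ck/\log M\leq1$ to the last integral.

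Among the remaining points of $Y$, choose a maximal set $Y^*$ for which the discs of radius $\rho(\zeta)/10$ about its points $\zeta$ are disjoint. It is finite by (\ref{level}). Each remaining point lies within $\rho(\zeta)/4$ of some $\zeta\in Y^*$, and $\rho$ and $u$ have comparable values at the two points. Hence
\begin{equation}\label{lower}
C\sum_{\zeta\in Y^*}\frac{\rho(\zeta)}{\ell(\zeta)}\geq c\log L-1.
\end{equation}

For $\zeta\in Y^*$, let $\mathcal F(\zeta)$ be the family given by Lemma \ref{wv} with $\rho=\rho(\zeta)$ and with $y_0$ a point of $Z$ nearest to $\zeta$. All its members have level at least $k+k_2$.

\medskip
{\it Step 4. Discs which leave the itinerary of $X$.} Choose $\eta'>0$ with $d^{k_2}\eta'<\inf_{V_R^+}G^+$. Since $g$ is unstably disconnected and $Z_{p_i}$ is invariant under multiplication by the unstable multiplier, there are maps $\chi_i=\psi_{p_i}\circ A$ with the following two properties. First, $\chi_i(\overline\bD_2)\subset N_i\cap\{G^+<\eta'\}$. Second, some Jordan curve in $\bD_1\setminus Z_{\chi_i}$ encloses a point of $\partial Z_{\chi_i}$. Both properties persist under small perturbations.

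Let $D\in\mathcal F(\zeta)$. We apply Lemma \ref{copy} to $\chi_1$ and $\chi_2$, put $j=n(D)+l$, and keep the copy of that $\chi_i$ for which $i\neq i(j)$. This gives a Jordan domain $O(D)\subset\frac32D$ and a closed disc $b(D)\subset O(D)$ such that
\begin{itemize}
\item $b(D)$ has radius $c\,s(D)$ and is centred on $\partial Z$;
\item $u\geq c\,d^{-n(D)}$ on $\partial O(D)$;
\item $g^j\psi(O(D))\subset N_i\cap\{G^+<\eta'\}$.
\end{itemize}
We claim that $O(D)\cap Y=\emptyset$. If $O(D)$ contained a point of $Y_m$, then $j\leq m-k_2$ by the choice of $\eta'$. Also $j\geq k+k_2$. So $g^j\psi$ would send this point into $N_{i(j)}$, which is disjoint from $N_i$.

Now let $D\in\mathcal F(\zeta)$ and $D'\in\mathcal F(\zeta')$ be such that $b(D)$ meets $b(D')$. We show that
\begin{equation}\label{compare}
|n(D)-n(D')|\leq C,\qquad C^{-1}\leq s(D)/s(D')\leq C.
\end{equation}
By Lemma \ref{wv} iii), there is a closed disc which contains $\zeta'$ and $2D'$, and on which $u\leq Cd^{-n(D')}$. It meets $O(D)$, and $\zeta'\notin O(D)$. So it meets $\partial O(D)$, and therefore $n(D')\leq n(D)+C$. By symmetry the first estimate follows.

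If $s(D')/s(D)$ is small, then $D'$ is a relatively small disc in $\frac74D$, and $u$ vanishes at its centre. The functions $u_\varphi$, $\varphi\in\mathcal D$, are equicontinuous on $\bD_{7/4}$. So $d^{n(D)}u(D')$ is small, which contradicts the first estimate. By symmetry (\ref{compare}) is proved.

\medskip
{\it Step 5. Counting.} Choose a maximal disjoint subfamily of the discs $b(D)$, and denote its members by $b(D_*)$. Then $\sum s(D_*)\leq CP_1(\psi)$. Assign each pair $(\zeta,D)$, where $\zeta\in Y^*$ and $D\in\mathcal F(\zeta)$, to some $D_*$ for which $b(D)$ meets $b(D_*)$.

Fix $D_*$, with radius $s$ and level $n$. By (\ref{compare}) and Lemma \ref{wv} ii), iii), every pair assigned to it satisfies
$$s(D)\leq Cs,\qquad cs\leq\rho(\zeta)\leq Cn^2s,\qquad{\rm dist}(\zeta,D_*)\leq C\rho(\zeta),\qquad\ell(\zeta)\geq c\log n.$$
By the separation of $Y^*$, there are boundedly many such $\zeta$ for each dyadic size of $\rho(\zeta)$. So there are at most $C\log n$ of them in all. Each occurs with boundedly many $D$, because the members of $\mathcal F(\zeta)$ are disjoint and (\ref{compare}) holds. Hence the sum of $s(D)/\ell(\zeta)$ over the pairs assigned to $D_*$ is at most $Cs$. By Lemma \ref{wv} i),
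$$\sum_{\zeta\in Y^*}\frac{\rho(\zeta)}{\ell(\zeta)}\leq C\sum_{\zeta\in Y^*}\ \sum_{D\in\mathcal F(\zeta)}\frac{s(D)}{\ell(\zeta)}\leq C\sum s(D_*)\leq CP_1(\psi).$$
For large $L$ this contradicts (\ref{lower}). \eproof

\begin{theorem}\label{disc}
Let $g\in\mathcal H_d$ be unstably disconnected, and let $\dT J^+=3$. Then $\delta^u\geq1$. If $K$ is disconnected, then $\delta^u>1$, and $\dH(W^u(p)\cap J)>1$ for every saddle point $p$.
\end{theorem}
\proof We may assume that $p$ is fixed. There is a curve $\psi_0=\psi_p\circ A_0$ which satisfies (\ref{closed}) for some $\Delta$. All nearby curves are embeddings on $\bD_1$ and satisfy (\ref{closed}) as well. Now combine Propositions \ref{pack} and \ref{crit}. \eproof

\section{Fractal Julia sets}
We return to the normalization $|a|\leq1$ and put the preceding results together.

\begin{theorem}\label{main}
Let $g\in\mathcal H_d$ and $|a|\leq1$. Then
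$$\dT J^+<\dH J^+\qquad\mbox{and}\qquad\dT J^++\dT J^--4<\dH J.$$
Moreover $\dT J^-<\dH J^-$ if $J$ is disconnected, if $|a|=1$, if $|a|<d^{-1/2}$, or if $g$ is hyperbolic.
\end{theorem}
\proof The set $J^\pm$ contains holomorphic discs and has no interior, so its topological dimension is $2$ or $3$. Since $\delta^{u/s}>0$, Lemma \ref{pesin} gives $\dH J^\pm>2$ and $\dH J>0$. It remains to consider the value $3$.

Suppose that $\dT J^+=3$. By (F1), either Theorem \ref{conn} or the second part of Theorem \ref{disc} applies. So $\delta^u>1$, and Lemma \ref{pesin} gives $\dH J^+>3$ and $\dH J>1$.

Suppose that $\dT J^-=3$. If $|a|=1$, we apply the previous paragraph to $g^{-1}$ and get $\delta^s>1$. Hence $\dH J^->3$, and $\dH J\geq2\delta^s>2$ by (\ref{lyap}).

If $|a|<1$, then $g^{-1}$ is unstably disconnected by (F1). So Theorem \ref{disc} gives $\delta^s\geq1$. Put $\lambda_{\max}=\max_K\log\|Dg\|$. By (\ref{lyap}) and Lemma \ref{pesin},
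\begin{equation}\label{two}
\dH J\geq\delta^s\left(2+\frac{\log|a|^{-1}}{\lambda_{\max}}\right)>2.
\end{equation}
This completes the proof of the two displayed inequalities.

We still have to treat $J^-$ when $|a|<1$. If $J$ is disconnected and $\dT J^-=3$, then Theorem \ref{disc} gives $\delta^s>1$, so $\dH J^->3$. If $|a|<d^{-1/2}$, then (\ref{lyap}) gives
$$\delta^s\leq\frac{2\log d}{\log d-2\log|a|}<1,$$
so $\dT J^-=2$ by the above. If $g$ is hyperbolic and $J$ is connected, then the stable slices are Cantor sets \cite[Corollary 5.9]{BS7}, and $\dT J^-=2$ by \cite[Theorem 3.2]{W}. \eproof

\noindent{\bf Remark.} The proof shows that $\dT J^-=2$ whenever $|a|<d^{-1/2}$. For hyperbolic mappings this follows from \cite[Corollary 4.9]{W}.

\begin{corollary}\label{zdunik}
Let $g\in\mathcal H_d$ and $|a|\leq1$. If $J$ is connected or $K^+$ has an interior point, then $\dH J^+>3$ and $\dH(W^u(p)\cap J)>1$ for every saddle point $p$.
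\end{corollary}
\proof If $J$ is connected, use (F1), Theorem \ref{conn} and Lemma \ref{pesin}. Otherwise $J^+$ separates $\bC^2$, so $\dT J^+=3$ \cite{HW}, and Theorem \ref{disc} applies. \eproof

\begin{corollary}\label{hyp}
Let $g\in\mathcal H_d$ be hyperbolic, and let $p\in J$. Then each of the sets
$$J,\qquad J^+,\qquad J^-,\qquad W^u_\epsilon(p)\cap J,\qquad W^s_\epsilon(p)\cap J$$
has Hausdorff dimension strictly greater than its topological dimension.
\end{corollary}
\proof For the first three sets use Theorem \ref{main} and the equality in (\ref{wolf}). For both notions of dimension, the dimension of $J^\pm$ is that of the unstable, respectively stable, slice plus $2$; see \cite[Section 1 and Theorem 3.2]{W}. \eproof

We close with a class of mappings for which we can also control $\dT J$. A {\it dominated splitting} on $J$ is a continuous invariant splitting $E^s\oplus E^c$ into complex lines such that
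$$\|Dg^n|_{E^s_x}\|\leq C\theta^n\|Dg^n|_{E^c_x}\|\qquad(x\in J,\ n\geq0)$$
for some $\theta<1$. Mappings of this kind are studied in \cite{LP} when $|a|<d^{-2}$. Nonhyperbolic examples are constructed in \cite{RT}.

\begin{theorem}\label{dom}
Let $g\in\mathcal H_d$ admit a dominated splitting on $J$. Then $\dT J<\dH J$.
\end{theorem}
\proof The product of the two norms above is comparable to $|a|^n$. If $|a|=1$, it follows that $g$ is hyperbolic. So let $|a|<1$. Then $E^s$ is uniformly contracted, and through each $x\in J$ there passes a local strong stable disc $W(x)\subset K^+$ tangent to $E^s$.

Cover $J$ by finitely many compact subsets $X$ for which, in suitable local coordinates, the discs $W(x)$ with $x\in X$ are graphs that are equal or disjoint. Let $\pi$ be the projection of $X$ along these graphs to a transversal disc. If $\pi(X)$ had an interior point, then by invariance of domain the graphs would fill a neighbourhood of a point of $J$. This neighbourhood would lie in $K^+$, which is impossible. So $\dT\pi(X)\leq1$.

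No fibre of $\pi$ contains a disc. Indeed, the maps $g^{-n}$ would be uniformly bounded on that disc, while their derivatives along it grow exponentially. So the fibres have topological dimension at most $1$. By Hurewicz's theorem \cite{HW}, $\dT J\leq2$, and $\dT J\leq1$ if all fibres are totally disconnected.

Suppose first that all fibres are totally disconnected. If $\dT J=0$, we are done. Otherwise some $X$ contains a nondegenerate continuum, and its projection is again nondegenerate. Then $K^+$ contains the product of a nondegenerate continuum and a disc, which has topological dimension $3$. Either $K^+=J^+$ or $J^+$ separates $\bC^2$, and in both cases $\dT J^+=3$. Theorem \ref{main} gives $\dH J>1$.

Suppose now that some fibre contains a nondegenerate continuum $Y$. Let $\phi=\log\|Dg^{-1}|_{E^s}\|$, and let $S_n\phi$ denote its Birkhoff sums under $g^{-1}$. If two points $y,y'\in Y$ stay $\epsilon$-close during $n$ backward iterations, then their iterates stay on common local strong stable discs. Hence
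$$|y-y'|\leq C\exp(-S_n\phi(y)+n\,\omega(\epsilon)),$$
where $\omega(\epsilon)\to0$ as $\epsilon\to0$. Since $Y$ is connected, every maximal $(n,\epsilon)$-separated subset of $Y$ satisfies $\sum e^{-S_n\phi(y)}\geq c\,e^{-n\omega(\epsilon)}$. So the pressure of $-\phi$ for $g^{-1}|_J$ is nonnegative. As $S_n\phi\geq cn-C$, the pressure of $-t\phi$ is positive for all $t<1$. The variational principle gives $\delta^s\geq1$. Now (\ref{two}) shows that $\dH J>2\geq\dT J$. \eproof

\end{document}
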